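# Nondegeneracy and uniqueness of three-ended constant scalar curvature metrics on the three-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every complete conformal metric of constant positive scalar curvature on the complement of three points in $S^3$ is nondegenerate, and is uniquely determined by the Delaunay metrics to which its ends are asymptotic. No restriction is placed on the necksizes. It follows that the whole moduli space of these metrics is a real analytic three-manifold, that the asymptotic data give an injective exact Lagrangian immersion of it into $\mathbb R^6$, and that it has no compact component.

## I. Introduction

Gluing methods have produced a great many complete metrics of constant positive scalar curvature (CPSC), but they say little about solutions far from the degenerate configurations at which they start. Let $\mathcal M_\Lambda$ be the space of complete conformal metrics of scalar curvature $n(n-1)$ on $S^n\setminus\Lambda$, where $\Lambda$ consists of $k$ points. When $k=2$ these are the rotationally symmetric Delaunay metrics [CGS]. When $k\ge3$ the space is nonempty [S1], and each end of each solution is asymptotic to a Delaunay metric [CGS], [KMPS].

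Mazzeo, Pollack and Uhlenbeck [MPU1] showed that $\mathcal M_\Lambda$ is a real analytic set. It is a $k$-dimensional manifold near any $g$ which is *nondegenerate*, meaning that $\Delta_g+n$ has no kernel in $L^2$.

Two basic questions go back to the beginning of this theory. The first, with which [MPU2] closes, is whether degenerate solutions exist. The second, raised in [MPo] and in [KMPS], is whether a solution is determined by its asymptotics. We answer both in the first case which does not reduce to an ODE.

**Theorem.** *Let $\Lambda\subset S^3$ consist of three points, and let $g\in\mathcal M_\Lambda$.*

*(a) The metric $g$ is nondegenerate.*

*(b) If $g'\in\mathcal M_\Lambda$ and the ratio $g'/g$ tends to $1$ at each point of $\Lambda$, then $g'=g$.*

Thus a three-ended solution is determined by the necksizes and phases of its ends.

Earlier nondegeneracy results with $k\ge3$ concern metrics with small necks. They cover the dipole metrics of [MPU2], the solutions of Mazzeo and Pacard [MPa], certain solutions near the ends of the moduli space [KMPS], and the solutions obtained by Li and Zhang [LZ] by inserting small ends.

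For constant mean curvature surfaces more is known. Triunduloids were classified in [GKS], and nondegeneracy of coplanar surfaces of genus zero was established in [KKR] and [GKKRS]. Those proofs rest on the conjugate minimal surface in $S^3$, for which no counterpart is known in the scalar curvature problem.

Our argument is of a different kind. A decaying Jacobi field, or the difference of two solutions with the same asymptotics, solves a linear equation $L\phi=V\phi$. With three ends, the Pohožaev identity forces $\phi$ to decay unusually fast. We cut the sphere into three mutually tangent caps and a core, and show that a rapidly decaying solution has more positive energy in the caps than the core can cancel.

This comparison needs accurate bounds on $V$ which hold for all solutions. We obtain them by showing that every three-ended solution is a completely monotone function of the squared distances to the punctures. The comparison is quantitative, and we do not obtain the theorem for $k\ge4$ or $n\ge4$.

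In §2 we recall the asymptotic theory and prove complete monotonicity. The estimates on the ends and on the core occupy §3 and §4. In §5 we prove the Theorem and apply it to the moduli space.

## II. Three-ended metrics: asymptotics and representation

### Coordinates and known results

Let $L=-\Delta+R/8$ be the conformal Laplacian of a background metric $g_0$. The metric $g=u^4g_0$ has scalar curvature $6$ when
$$Lu=\tfrac34u^5. \tag{2.1}$$
The function $\phi/u$ is annihilated by $\Delta_g+3$ exactly when $L\phi=\frac{15}4u^4\phi$. We pass freely between round, flat and cylindrical backgrounds, transforming $\phi$ in the same way as $u$.

All triples of points are conformally equivalent. So we write $S^3\subset\{(x,x')\in\mathbb R^2\times\mathbb R^2\}$ and take $p_1,p_2,p_3$ to be the vertices of an equilateral triangle on the circle $x'=0$.

To study the end at $p_3$, send $p_3$ to $\infty$ and $p_1,p_2$ to unit vectors $\pm\mathbf e\in\mathbb R^3$. Let $(r,\omega)$ be polar coordinates, and put
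$$c=\omega\cdot\mathbf e,\qquad t=\log(r/3),\qquad z=e^{-t}=3/r .$$
The conformal factor relative to the cylinder $dt^2+d\omega^2$ is $v=r^{1/2}u$. The other two ends are treated symmetrically.

The end $\mathcal E_i=\{t\ge0\}$ is the punctured cap $\{x\cdot p_i\ge\frac12\}$. These three caps are mutually tangent, and we call the closure $\Omega$ of their complement the core.

A Delaunay solution is a solution $v_D(t)$ of (2.1) on the cylinder whose orbit $(v_D,v_D')$ lies in
$$\mathcal O=\{(v,v'):v>0,\ 4v'^2<v^2-v^6\}.$$
It is periodic. The positive functions $\zeta_\pm=e^{\pm t}(\frac12v_D\pm v_D')$ solve its Jacobi equation on spherical harmonics of degree one. We use the following known facts; all the expansions may be differentiated.

**(A)** ([CGS]; [KMPS], Theorem 1.) On each end, a solution satisfies $v=v_D+O(e^{-t})$ for some Delaunay solution $v_D$.

**(B)** ([MPU1], §4; [KMPS], Corollary 1, iterated.) Suppose $\phi\in L^2$ solves $L\phi=V\phi$ on a half-cylinder, where $V=\frac{15}4v_D^4+O(e^{-t})$. Then
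$$\phi=\zeta_-(t)\,\mathbf a\cdot\omega+O(e^{-\gamma t})$$
for some $\mathbf a\in\mathbb R^3$ and $\gamma>1$. If $\mathbf a=0$, then $\phi=O(e^{-\gamma t})$ for every $\gamma<\delta$, where $\delta$ is the Floquet exponent of $y''=(\frac{25}4-\frac{15}4v_D^4)y$. In that case we say that $\phi$ *decays fast*. Since $v_D<1$, we have $\delta\ge\sqrt{5/2}>1.58$.

**(C)** ([S2]; see also [P].) Every round ball whose closure misses $\Lambda$ has convex boundary with respect to $g$.

By approximation, (C) applies to half-spaces in $\mathbb R^3$ which miss the axis $\mathbb R\mathbf e$. It follows that $u$ is invariant under rotations about this axis and is nonincreasing in the distance from it. In the round picture, $u$ is therefore a smooth function of $x$ on the closed unit disc with $\Lambda$ removed. We call such functions *invariant*.

### A maximum principle on the light cone

On the cone $\mathcal C=\{(x_0,x):|x|\le x_0\}$, use the linear coordinates $a_i=2(x_0-x\cdot p_i)$, and write $\partial_i=\partial/\partial a_i$. When $x_0=1$, $a_i$ is the squared chordal distance to $p_i$. We have
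$$\square=\partial_{x_0}^2-\Delta_x=12(\partial_1\partial_2+\partial_1\partial_3+\partial_2\partial_3).$$
As in the ambient construction [FG], $\square$ acts on functions homogeneous of degree $-\frac12-m$ as the conformal Laplacian of $S^{3+2m}$ acts on functions of $x$.

Extend a solution $u$ to a function $U$ of degree $-\frac12$. Then $\square U=\frac34U^5$. Up to a constant factor, the flat conformal factor for the end at $p_3$ is the restriction of $U$ to
$$a_1=r^2-2rc+1,\qquad a_2=r^2+2rc+1,\qquad a_3=4 .$$
On this section, acting on functions of degree $d$,
$$\partial_{1,2}=\mp\frac1{4r}\partial_c+\frac1{4r^2}(r\partial_r-c\partial_c),\qquad 4\partial_3=d-c\partial_c-\frac{r^2+1}{2r^2}(r\partial_r-c\partial_c).$$
By (A), every derivative of $U$ is therefore $O(U)$ as $r\to\infty$, and
$$U\asymp r^{-1/2},\quad -\partial_3U\asymp U,\quad \partial_1U,\ \partial_2U=o(U),\quad \partial_1\partial_2U=o(r^{-2}U). \tag{2.2}$$
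The second relation holds because $\frac12v_D+v_D'>0$.

**(2.3) Lemma.** *Let $f$ be smooth away from the rays over $\Lambda$ and homogeneous of degree $-\frac12-m$, where $m\ge1$ is an integer. Suppose $(\square-\frac{15}4U^4)f\ge0$. On the flat section for each end, suppose that $f\ge-o(U)$ if $m=1$, and that $f\ge-CU$ if $m\ge2$. Then $f\ge0$.*

*Proof.* Put $J=\square-\frac{15}4U^4$. The monotonicity obtained from (C) says that $(\partial_i+\partial_j)U\le0$ for $i\ne j$. Hence $F_0=-\sum\partial_iU$ is a nonnegative solution of $JF_0=0$. It is comparable to $U$ on each end by (2.2), so it is positive. The case $m=1$ follows from the maximum principle for $f/F_0$ on $S^5\setminus\Lambda$.

Now let $m\ge2$ and $q=x_0^2-|x|^2$. The function $F_1=q^{(1-m)/2}F_0$ satisfies $JF_1=(m^2-1)F_1/q$. Choose a smooth $F_2\ge0$, of the same degree as $f$, which near $p_3$ equals
$$|\partial_3U|\,a_3^{1-m-\epsilon}(a_1+a_2)^\epsilon,$$
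and similarly near $p_1$ and $p_2$. When $\epsilon=0$, we have for large $r$
$$JF_2=(m-1)a_3^{-m}\big(\tfrac34U^5-12\,\partial_1\partial_2U\big)\asymp r^{-2}F_2 .$$
For $\epsilon>0$ the additional terms are $O(\epsilon r^{-2}F_2)$. Fix $\epsilon$ small and then $N$ large, so that $F=NF_1+F_2$ satisfies $JF>0$ on $|x|<1$.

The negative part of $f/F$ tends to zero at the unit circle, including at $\Lambda$. A negative interior minimum would contradict $Jf\ge0$ and $JF>0$. ∎

### The integral representation

**(2.4) Proposition.** *For each $g\in\mathcal M_\Lambda$ there is a finite positive measure $\nu$ on the simplex $\{\xi_i\ge0,\ \sum\xi_i=1\}$ such that*
$$U=\int(\xi\cdot a)^{-1/2}\,d\nu(\xi). \tag{2.5}$$

*Proof.* We first show that $(-\partial)^\gamma U\ge0$ for every multi-index $\gamma$. Differentiate $\square U=\frac34U^5$. For $|\gamma|=1$ this gives $J(-\partial)^\gamma U=0$. For $|\gamma|\ge2$ it expresses $J(-\partial)^\gamma U$ as a polynomial with nonnegative coefficients in the $(-\partial)^{\gamma'}U$ of lower order. The claim follows by induction from (2.2) and Lemma (2.3).

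The Bernstein–Choquet theorem [Ch] states that a completely monotone function on an open convex cone is the Laplace transform of a unique positive measure. Every direction in $\mathcal C$ is a nonnegative combination of the $\partial_i$, so $U=\int e^{-\xi\cdot a}d\mu(\xi)$.

Applying the same theorem to $-\partial_iU$ shows that $\xi_i\,d\mu\ge0$. Thus $\mu$ is supported in the closed positive octant. It is homogeneous, and integrating along rays gives (2.5). ∎

Call a positive function *admissible* if it has the form (2.5) and satisfies $Lu\ge\frac34u^5$. Convex combinations of solutions are admissible. Every potential below has the form
$$V=\frac{15}4\int_0^1\big((1-s)u_0+su_1\big)^4ds, \tag{2.6}$$
where $u_0,u_1$ are solutions, possibly equal, with the same $v_D$ on each end.

**(2.7) Corollary.** *On the round sphere, $V\le\frac{15}4(1-|x|^2)^{-1}$. Where $a_3\ge a_1+a_2$, we also have $V\le\frac{15}4\cdot\frac3{a_1a_2}$.*

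*Proof.* Let $Q=\sum_{i<j}\xi_i\xi_j$. Then $\square(\xi\cdot a)^{-1/2}=9Q\,(\xi\cdot a)^{-5/2}$. So every admissible $u$ satisfies $u^4\le\sup_\xi12Q/(\xi\cdot a)^2$.

With $y=\sum\xi_ip_i$, this quotient equals $(1-|y|^2)/(1-x\cdot y)^2$, which is at most $(1-|x|^2)^{-1}$. If $a_3\ge a_1+a_2$, then
$$\xi\cdot a\ge(\xi_1+\xi_3)a_1+(\xi_2+\xi_3)a_2\ge2\sqrt{a_1a_2Q}.\qquad ∎$$

## III. The estimate on an end

Throughout this section we work on one end, with the cylindrical background. Bars, inner products and norms refer to the probability measure on $S^2$. We write $P_l(c)$ for the Legendre polynomials, $Y_l=\sqrt{2l+1}\,P_l$, and $V=\sum V_l(t)P_l$.

The notation $f\ll h$ means that each Legendre coefficient of $f$ is bounded in absolute value by the corresponding coefficient of $h$. This relation is preserved under products, because $P_iP_j$ has nonnegative coefficients. Put
$$G=(1-2c/r+r^{-2})^{-1/2},\qquad \Gamma=G-1=\sum_{l\ge1}r^{-l}P_l .$$

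### Bounds for the potential

**(3.1) Lemma.** *For $t\ge0$:*

*(i) $0\le V_0\le\frac{15}4+0.3z^2$.*

*(ii) No nonzero solution of $y''=(\frac94-V_0)y$ has two zeros.*

*(iii) $V-V_0\ll W-\overline W$, where*
$$W=9.25\,\Gamma+10.05\,\Gamma^2+5.3\,\Gamma^3+1.1\,\Gamma^4=1.1G^4+0.9G^3+0.75G^2+0.65G-3.4 .$$

*Proof.* All three statements survive averaging in (2.6); for (ii) this is because it amounts to positivity of a quadratic form. So we may assume $V=\frac{15}4v^4$ with $u$ admissible. Let $\theta=\frac12-\bar v'/\bar v$.

We first claim that
$$\bar v^4\le4\theta(1-\theta). \tag{3.2}$$
The function $u$ is a supersolution in the sense of distributions on all of $\mathbb R^3$. Hence $\bar v''\le\frac14\bar v-\frac34\bar v^5$ on the whole line.

It follows that $\mathcal H=4\bar v'^2-\bar v^2+\bar v^6$ is nondecreasing in any direction in which $\bar v$ decreases. Also, a critical point of $\bar v$ with $\mathcal H>0$ is a strict maximum. If $\mathcal H>0$ at some point, then $\bar v$ would decrease to zero in finite time in one direction. So $\mathcal H\le0$, which is (3.2).

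Next consider a single term of (2.5). With $\alpha=\xi_1+\xi_2$ and some $|b|\le1$, write
$$\xi\cdot a=\alpha(r^2-2brc+1)+4\xi_3=\kappa(1-2\sigma c+\sigma^2),\qquad|\sigma|<1 .$$
Then $\kappa+\alpha^2b^2r^2/\kappa=\alpha(r^2+1)+4\xi_3$. This gives $\tau:=\alpha r^2/\kappa\le1$ and $\sigma=b\tau/r$. Differentiating it gives
$$\vartheta:=\frac{r\,\partial_r\kappa}{2\kappa}=\frac{\tau-\sigma^2}{1-\sigma^2}.$$
For $r\ge3$ we have $\sigma^2\le\tau^2/9$, and hence $\tau^2\le\vartheta\le1$. Therefore
$$\tau=\vartheta+\sigma^2(1-\vartheta)\le\Theta(\vartheta),\qquad\text{where }\ \Theta(\vartheta):=\vartheta+\tfrac19\vartheta(1-\vartheta).$$

Take averages with respect to the probability measure proportional to $\kappa^{-1/2}d\nu$. The average of $\sum\sigma^lP_l$ is $v/\bar v$, and the average of $\vartheta$ is $\theta$. Since $\Theta$ is concave,
$$\varepsilon:=v/\bar v-1\ll\Theta(\theta)\,\Gamma .$$
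For $j=1,2,3,4$, the maxima on $[0,1]$ of $15\theta(1-\theta)\binom4j\Theta(\theta)^j$ are, to three decimals, $9.222$, $10.038$, $5.259$ and $1.084$. Together with (3.2) this proves (iii).

The mean of $6\Gamma^2+4\Gamma^3+\Gamma^4$ is $(1-r^{-2})^{-2}-1\le0.266z^2$. So
$$V_0\le\max_\theta\,15\theta(1-\theta)\big(1+0.266\,\Theta(\theta)^2z^2\big).$$
The right side is convex in $z^2$, equals $\frac{15}4$ at $z=0$, and is less than $4.05$ at $z=1$. This proves (i).

For (ii), note that $v$ is a convex function of $c$ by (2.5). The distribution of $v-\min v$ is therefore a mixture of uniform distributions on intervals $[0,Z]$. Its third central moment is $\frac14\mathbb E[Z(Z-\mathbb EZ)^2]\ge0$.

Let $m_j$ be the mean of $(1+\varepsilon)^j$. Since $\varepsilon>-1$,
$$2+3m_5-5m_4=\overline{10\varepsilon^3+10\varepsilon^4+3\varepsilon^5}\ge0 .$$
Using $\bar v''\le\frac14\bar v-\frac34m_5\bar v^5$ and (3.2), we find
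$$(\bar v^3)''/\bar v^3\le\tfrac94-\tfrac34\bar v^4(2+3m_5)\le\tfrac94-V_0 .$$
So the equation in (ii) has a positive supersolution, and (ii) follows. ∎

We need numerical bounds for the matrix of $V-V_0$. By (iii), its entries are dominated by those of $W-\overline W$. Set
$$m_{ij}=\langle(W-\overline W)Y_i,Y_j\rangle,\qquad n_{ij}=\Big(\sum_{l\ge j}m_{il}^2\Big)^{1/2}.$$
The $m_{ij}$ are elementary integrals, and by Parseval's identity so are the $n_{ij}^2$.

At $z=1$, the $l$-th Legendre coefficients of $G^2$, $G^3$ and $G^4$ are $2l+1$ times $\frac32Q_l(\frac53)$, $\frac98\,3^{-l}$ and $-\frac94Q_l'(\frac53)$ respectively. Here $Q_l$ is the Legendre function of the second kind, and $Q_0(\frac53)=\log2$. The coefficients of $W$ are then
$$0.434,\ 3.567,\ 2.066,\ 1.015,\ 0.458,\ 0.195,\ 0.081,\ \dots$$

Each $m_{ij}$ and $n_{ij}^2$ is a power of $z$ times a series in $z^2$ with nonnegative coefficients. It can therefore be bounded on $[0,1]$ using its leading term and its value at $z=1$. This gives the following table.

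| quantity | value at $z=1$ | bound for $0\le z\le1$ |
|---|---|---|
| $m_{01}$ | 2.0597 | $2.06z$ |
| $m_{11}$ | 0.826 | $0.83z^2$ |
| $n_{02}$ | 1.014 | $\kappa_0:=1.02z^2$ |
| $n_{12}$ | 2.412 | $z\sqrt{2.54+3.29z^2}\le\kappa_1:=1.74z+0.68z^3$ |
| $m_{22}$ | 0.721 | $0.51z^2+0.22z^4$ |
| $m_{23}$ | 2.088 | $1.57z+0.52z^3$ |
| $m_{33}$ | 0.653 | $0.66z^2$ |
| $n_{24}$ | 0.984 | $0.99z^2$ |
| $n_{34}$ | 2.260 | $2.27z$ |
| $\sum_{l\ge1}W_l$ | 7.434 | $7.44z$ |

**(3.3) Lemma.** *If $f(c)$ is orthogonal to $Y_0$ and $Y_1$, then*
$$\langle(-\Delta_\omega+\tfrac14-V)f,f\rangle\ge(\tfrac{25}4-V_0-D)\|f\|^2,\qquad D=z^2+0.76z^4 .$$

*Proof.* The eigenvalues of $-\Delta_\omega+\frac14$ are $(l+\frac12)^2$. Split $f$ into its parts of degree $2$, degree $3$ and degree at least $4$. It then suffices to bound by $D$ the largest eigenvalue of
$$\mathsf M=\begin{pmatrix}0.51z^2+0.22z^4&1.57z+0.52z^3&0.99z^2\\1.57z+0.52z^3&0.66z^2-6&2.27z\\0.99z^2&2.27z&7.44z-14\end{pmatrix}.$$
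The off-diagonal entries are nonnegative, so it is enough to find a positive vector $\mathsf k$ with $\mathsf M\mathsf k\le D\mathsf k$. Take $\mathsf k=(1,\ 0.31z+0.07z^3,\ 0.23z^2)$. The components of $(D-\mathsf M)\mathsf k$ are at least
$$0.003z^2,\qquad z(0.29-0.517z^2+0.259z^4),\qquad z^2\big(0.23(14+D-7.44z)-1.853\big).$$
All three are positive, the last because $14+D-7.44z\ge8.32$. ∎

### Solutions of fast decay

As in [MPa] and [KMPS], we integrate the two lowest modes in from infinity and treat the others by the maximum principle. Lemma (3.1) lets us do this on the entire cap, with constants independent of the solution.

**(3.4) Proposition.** *Let $\phi\not\equiv0$ be an invariant solution of $L\phi=V\phi$ on $\mathcal E_i$ which decays fast. Then at $t=0$,*
$$-\langle\phi,\phi_t\rangle>\tfrac34\|\phi\|^2+\tfrac{21}4\bar\phi^{\,2}.$$

*Proof.* Write $\phi=y_0Y_0+y_1Y_1+\phi^\perp$ and $\eta=\|\phi^\perp\|$. Since $|2-V_0|\le2.05$, the preceding bounds give
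$$\begin{aligned}
|y_0''+\tfrac74y_0|&\le2.05|y_0|+2.06z|y_1|+\kappa_0\eta,\\
|y_1''-(\tfrac94-V_0)y_1|&\le0.83z^2|y_1|+2.06z|y_0|+\kappa_1\eta,\\
\eta''&\ge(\tfrac{25}4-V_0-D)\eta-\kappa_0|y_0|-\kappa_1|y_1|,
\end{aligned} \tag{3.5}$$
the last wherever $\eta>0$.

*Step 1: comparison functions.* Put
$$\begin{aligned}
w_0&=0.14z^2+0.05z^4,& w_1&=0.22z+0.14z^3,\\
E&=0.001+1.39z^2+1.44z^4,& \beta&=1.58-0.34z^2-0.24z^4 .
\end{aligned}$$
Multiplying out shows that
$$E>D+\kappa_0w_0+\kappa_1w_1, \tag{3.6}$$
and that
$$\beta^2-\beta'\le2.4964-1.7544z^2-1.382z^4\le\tfrac52-0.3z^2-E .$$
By Lemma (3.1)(i), $\exp(-\int\beta)$ is thus a positive supersolution of
$$X''=(\tfrac{25}4-V_0-E)X .$$
The decaying solution with $X(0)=1$ is consequently positive, and it satisfies $-X'/X\ge\beta\ge1$. Because of the constant term in $E$, its rate of decay is strictly less than $\delta$. Hence $\eta/X\to0$, and $\eta/X$ attains its maximum $M$ on $[0,\infty)$.

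We also have
$$\begin{aligned}
w_0''-2\beta w_0'+(0.45-0.3z^2-E)w_0&\ge\kappa_0+2.06zw_1,\\
w_1''-2\beta w_1'+(4-0.83z^2-E)w_1&\ge\kappa_1+2.06zw_0 .
\end{aligned}$$
To check these, divide by $z^2$ and by $z$ respectively. The left sides become concave in $z^2$ and the right sides convex, so only the endpoints matter. At $z=0$ the inequalities follow from $1.50>1.48$ and $1.79>1.74$. At $z=1$ they follow from $1.81>1.77$ and $2.88>2.82$.

Since $w_j'<0$, the functions $X_j=w_jX$ therefore satisfy
$$\begin{aligned}
X_0''&\ge2.05X_0+2.06zX_1+\kappa_0X,\\
X_1''-(\tfrac94-V_0)X_1&\ge0.83z^2X_1+2.06zX_0+\kappa_1X .
\end{aligned} \tag{3.7}$$

*Step 2: $|y_j|\le MX_j$.* Let $K(t,\cdot)$ solve $y''=(\frac94-V_0)y$ with value $0$ and derivative $1$ at $t$. By Lemma (3.1),
$$0\le K(t,s)\le\tfrac23\sinh\tfrac32(s-t)\qquad\text{for }s\ge t.$$
The corresponding kernel for $y''+\frac74y$ is at most $s-t$ in absolute value.

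The functions $y_j$ and $X_j$ are $O(e^{-1.55t})$, so we may apply variation of parameters from infinity to (3.5) and (3.7). For $d_j=(|y_j|-MX_j)_+$ this gives
$$d_0(t)\le\int_t^\infty(s-t)(2.05d_0+2.06zd_1)\,ds,\qquad d_1(t)\le\int_t^\infty K(t,s)(0.83z^2d_1+2.06zd_0)\,ds .$$
Since $2.05<1.55^2$, the right side is a contraction in the norm $\max_j\sup_{t\ge T}e^{1.55t}d_j$ when $T$ is large. So $d_j=0$ on $[T,\infty)$, and then everywhere by Gronwall's inequality. In particular $M>0$.

*Step 3: the high modes.* Suppose $\eta=MX$ at some $t>0$. Then (3.5), (3.6) and Step 2 give $\eta''>MX''$ there, which is impossible because $\eta\le MX$. So the maximum is attained at $t=0$. Thus $\eta(0)=M$ and $\eta'(0)\le MX'(0)\le-M$, and at $t=0$
$$-\langle\phi^\perp,\phi^\perp_t\rangle-\tfrac34\|\phi^\perp\|^2\ge\tfrac14M^2. \tag{3.8}$$

*Step 4: the low modes.* Normalize $M=1$. Since $X\le z$, we have
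$$|y_1|\le0.22z^2+0.14z^4,\qquad |y_0|\le0.14z^3+0.05z^5,$$
and then by (3.5)
$$|y_1''|\le2.24z^2+1.69z^4,\qquad |y_0''|\le2.49z^3 .$$
Taylor's formula gives
$$|y'(0)+y(0)/h|\le\frac1h\Big(|y(h)|+\int_0^h(h-t)|y''|\,dt\Big).$$
Taking $h=\frac13$ for $y_1$ and $h=\frac1{10}$ for $y_0$, we obtain $|y_1'+3y_1|\le0.95$ and $|y_0'+10y_0|\le1.46$ at $t=0$. Completing squares,
$$-y_1y_1'-\tfrac34y_1^2\ge-\frac{0.95^2}9,\qquad -y_0y_0'-6y_0^2\ge-\frac{1.46^2}{16}.$$
These two losses total less than $0.234$. Adding them to (3.8) proves the proposition. ∎

## IV. The estimate on the core

We return to the round metric. The core $\Omega$ lies over the equilateral triangle with barycentric coordinates $\lambda_i=(1-2x\cdot p_i)/3$, and $a_i=1+3\lambda_i$. Volume on $\Omega$ and area on $\partial\Omega$ project to the uniform measures on this triangle and on its boundary. We write $[f]$ and $[f]_\partial$ for the corresponding averages.

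**(4.1) Proposition.** *For every smooth invariant $f$ on $\Omega$,*
$$\big[\,|\nabla f|^2+(\tfrac34-V)f^2\big]+2[f^2]_\partial+21[f]_\partial^2\ge0 .$$

We remove the term $2[f^2]_\partial$ by a ground state substitution, and then apply a Poincaré inequality.

### The substitution

Let $A=\sum_{i<j}\lambda_i\lambda_j=(1-|x|^2)/3$, $B=\lambda_1\lambda_2\lambda_3$ and $H=B/A$. Decomposing $A$ and $B$ into spherical harmonics gives
$$\Delta A=\tfrac43-8A,\qquad\Delta B=-\tfrac23+\tfrac73A-15B,$$
and direct differentiation gives
$$|\nabla A|^2=\tfrac43A(1-3A),\qquad\nabla A\cdot\nabla B=\tfrac23A^2-6AB .$$
Hence
$$\Delta H=1-3H-\frac{2(1-2H)}{3A}.$$
On $\partial\Omega$, $H$ vanishes and its outward normal derivative is $-1/\sqrt3$.

**(4.2) Lemma.** *The function $F=1+H$ satisfies $F\big(\Delta F+(V-\frac34)F\big)\le\frac{15}4$ on $\Omega$.*

*Proof.* If $V\le\frac{15}4\rho$, the expression is at most $(1+H)S$, where
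$$S=\tfrac{15}4(1+H)\rho+\tfrac14-\tfrac{15}4H-\frac{2(1-2H)}{3A}.$$

Suppose first that every $\lambda_i\le\frac23$, so that $\frac29\le A\le\frac13$. By Corollary (2.7) we may take $\rho=1/(3A)$. Then $S$ is increasing in $H$, and $H\le A/3$. Therefore
$$(1+H)S\le\Big(1+\frac A3\Big)\Big(\frac7{12A}+\frac{10}9-\frac{5A}4\Big).$$
The right side decreases in $A$, and is less than $3.72$ at $A=\frac29$.

Otherwise we may assume $h=\lambda_1+\lambda_2\le\frac13$, so that $a_3\ge a_1+a_2$. Put $p=\lambda_1\lambda_2\le h^2/4$ and $N=a_1a_2$. Then
$$A=h(1-h)+p,\qquad N=1+3h+9p=9A+(1-3h)^2,$$
and we may take $\rho=3/N>1$.

Fix $h$. We have $\partial_pH=h(1-h)^2/A^2>0$, and so $H\le\frac2{27}$. Using $A/N\le\frac19$ and $A\le h(1-\frac34h)$,
$$A^2\,\partial_pS\ge\frac{4h(1-h)^2}{3A}+\frac23(1-2H)-\frac{405}4(1+H)\frac{A^2}{N^2}\ge\frac{64}{81}+\frac{46}{81}-\frac{145}{108}>0 .$$
It therefore suffices to take $p=h^2/4$. There $(1+H)S$ equals
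$$\frac{4-2h-h^2}{(4-3h)^2}\left(\frac{45(4-2h-h^2)}{(2+3h)^2}+\frac{4-18h+15h^2}4-\frac{8(4-5h+2h^2)}{3h(4-3h)}\right).$$
The maximum of this rational function on $(0,\frac13]$ is attained near $h=0.215$ and is less than $3.67$. ∎

### The Poincaré inequality

**(4.3) Lemma.** *For Lipschitz invariant $\psi$ on $\Omega$,*
$$\tfrac{15}4[\psi^2]\le[\,|\nabla\psi|^2]+21[\psi]_\partial^2 .$$

*Proof.* Let $(i,j,k)$ run over cyclic permutations of $(1,2,3)$, and put $d_k=\partial\psi/\partial\lambda_i-\partial\psi/\partial\lambda_j$. Since $\nabla\lambda_i\cdot\nabla\lambda_j=-\lambda_i\lambda_j-\lambda_k/3$,
$$|\nabla\psi|^2=\sum(\lambda_i\lambda_j+\tfrac13\lambda_k)d_k^2 .$$
The $d_k$ sum to zero, so two of the numbers $s_k=\lambda_kd_k$ have nonpositive product, say $s_1s_2\le0$. Then
$$\sum(\lambda_k-\lambda_i\lambda_j)d_k^2=(s_1+s_2-s_3)^2-4s_1s_2\ge0 .$$
Consequently $|\nabla\psi|^2\ge\frac43\sum\lambda_i\lambda_jd_k^2$.

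The form $[\sum\lambda_i\lambda_jd_k^2]$ is diagonalized by the orthogonal polynomials on the triangle, with eigenvalue $l(l+2)$ in degree $l$ (see [DX]).

Split $\psi$ into its average over the three rotations of the triangle and a remainder. The two parts are orthogonal for every term in the inequality, so we treat them separately. The remainder has mean zero, and so satisfies $[\,|\nabla\psi|^2]\ge4[\psi^2]$.

A rotation-invariant $\psi$ has no component of degree one. With $\mathcal D=[\,|\nabla\psi|^2]$, it therefore satisfies $[\psi^2]\le[\psi]^2+\frac3{32}\mathcal D$. By the divergence theorem in the plane, $[\psi]_\partial-[\psi]=\frac12[x\cdot\partial_x\psi]$. Also
$$(x\cdot\partial_x\psi)^2\le\frac{|x|^2}{1-|x|^2}|\nabla\psi|^2,\qquad \Big[\frac1{1-|x|^2}\Big]=-\frac4{\sqrt3}\int_0^{\pi/3}\log\big(1-\tfrac14\sec^2s\big)\,ds<1.563 .$$
Hence $([\psi]-[\psi]_\partial)^2\le0.141\,\mathcal D$. Using $(a+b)^2\le\frac{28}5a^2+\frac{28}{23}b^2$, we get
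$$\tfrac{15}4[\psi^2]\le21[\psi]_\partial^2+\tfrac{15}4\big(\tfrac3{32}+\tfrac{28}{23}\cdot0.141\big)\mathcal D .$$
The coefficient of $\mathcal D$ is less than $0.996$. ∎

*Proof of Proposition (4.1).* Write $f=F\psi$. The gradient of $F$ is bounded and $\Delta F$ is integrable, so the three cusps of $\Omega$ do not affect integration by parts.

We have $|\partial\Omega|=9\pi$ and $|\Omega|=3\sqrt3\pi/2$. The boundary term arising from the normal derivative of $F$ is therefore exactly $-2[f^2]_\partial$. Thus
$$\big[\,|\nabla f|^2+(\tfrac34-V)f^2\big]+2[f^2]_\partial=\big[F^2|\nabla\psi|^2-F(\Delta F+(V-\tfrac34)F)\psi^2\big].$$
Since $F\ge1$, and $\psi=f$ on $\partial\Omega$, the result follows from Lemmas (4.2) and (4.3). ∎

## V. Proof of the Theorem and applications to the moduli space

### Proof of the Theorem

For (a), take $u_0=u_1=u$ and let $\phi$ be an $L^2$ Jacobi field. For (b), let $u_0,u_1$ be the two solutions, which have the same $v_D$ on each end, and let $\phi=u_1-u_0$. In both cases $L\phi=V\phi$ with $V$ as in (2.6), and (B) applies on each end. We must show that $\phi=0$.

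*The function $\phi$ is invariant.* In case (b) this is already known. In case (a), expand $\phi$ in a Fourier series in the argument of $x'\in\mathbb C$. The component of frequency $m\ge1$ has the form $(x')^mf(x)$. The extension of $f$ of degree $-\frac12-m$ solves $\square f=\frac{15}4U^4f$ and is $o(U)$ on each end. Applying Lemma (2.3) to $\pm\operatorname{Re}f$ and $\pm\operatorname{Im}f$ gives $f=0$.

*The function $\phi$ decays fast.* Let $K$ be a conformal vector field on $S^3$, and put $Z=(K+\frac16\operatorname{div}K)(u_0+u_1)$. Conformal covariance of $L$ gives
$$ZL\phi-\phi LZ=\tfrac34\operatorname{div}(\Psi K),\qquad\Psi=u_0u_1^5-u_0^5u_1-\tfrac23(u_1^6-u_0^6).$$
In case (a) both sides vanish. In case (b), $\Psi=O(\phi^2)=O(e^{-2t})$ while $K=O(e^t)$, so $\Psi K$ has no flux at infinity.

On the $i$-th end, $Z=\zeta_+\,\mathbf b_i\cdot\omega+O(1)$, where $\mathbf b_i$ corresponds to $K(p_i)$ under a linear isomorphism. The Wronskian $\varpi_i$ of $\zeta_+$ and $\zeta_-$ on this end is a nonzero constant. Green's formula now gives
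$$\sum_i\varpi_i\,\mathbf a_i\cdot\mathbf b_i=0,$$
with $\mathbf a_i$ as in (B). A conformal field can vanish at two of the points and take any prescribed value at the third. Hence every $\mathbf a_i$ is zero.

*Conclusion.* Suppose $\phi\not\equiv0$. By analyticity it does not vanish identically on any end. Let $f$ denote $\phi$ in the round background, and let $s$ be the spherical distance from $p_i$. On $\mathcal E_i$ the cylindrical function is $(\sin s)^{1/2}f$, and the boundary $t=0$ is $s=\pi/3$.

Integrating $fLf=Vf^2$ over $\Omega$ and using Proposition (3.4),
$$\int_\Omega|\nabla f|^2+(\tfrac34-V)f^2=4\pi\sum_i\big\langle\phi,\phi_t+\tfrac14\phi\big\rangle\Big|_{t=0}<-4\pi\sum_i\Big(\tfrac12\|\phi\|^2+\tfrac{21}4\bar\phi^{\,2}\Big)\Big|_{t=0}.$$
On $\partial\Omega$ we have $\phi^2=\frac{\sqrt3}2f^2$. Dividing by $|\Omega|$ and applying the Cauchy–Schwarz inequality to the three means gives
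$$\big[\,|\nabla f|^2+(\tfrac34-V)f^2\big]<-2[f^2]_\partial-21[f]_\partial^2 .$$
This contradicts Proposition (4.1). ∎

### The moduli space

Let $\mathcal A:\mathcal M_\Lambda\to\mathcal O^3\subset\mathbb R^6$ assign to a solution the three pairs $(v_i,v_i')=(v_D(0),v_D'(0))$ of its ends. We give $\mathbb R^6$ the symplectic form $\sum dv_i\wedge dv_i'$. The Lagrangian nature of such asymptotic maps is discussed in [MPo], where the question of their injectivity is raised.

**(5.1) Corollary.** *The space $\mathcal M_\Lambda$ is a real analytic manifold of dimension three, and $\mathcal A$ is an injective exact Lagrangian immersion. No component of this manifold is compact.*

*Proof.* By [MPU1], §5, a neighbourhood of a nondegenerate solution is a real analytic three-manifold. On it, the Delaunay parameters and the exponentially decaying remainders vary smoothly, and tangent vectors are Jacobi fields of the form $\dot v_D+O(e^{-\gamma t})$, $\gamma>0$, on each end.

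By part (a) of the Theorem this description applies at every point. A vector in the kernel of $d\mathcal A$ lies in $L^2$, hence vanishes. Injectivity of $\mathcal A$ is part (b).

For exactness, consider the renormalized volume
$$\mathcal V=\lim_{T\to\infty}\Big(\operatorname{Vol}_g\big(S^3\setminus\textstyle\bigcup_i\{t_i>T\}\big)-4\pi\sum_i\int_0^Tv_{D,i}^6\,dt\Big),$$
where $t_i$ and $v_{D,i}$ are the coordinate and the Delaunay solution on $\mathcal E_i$. A Jacobi field satisfies $3u^5\phi=uL\phi-\phi Lu$, so the variation of each term is a boundary term. The contributions at $t_i=T$ cancel in the limit, leaving
$$d\mathcal V=8\pi\sum_i(v_i'\,dv_i-v_i\,dv_i').$$
So $\mathcal A$ is exact Lagrangian. A compact component would be a closed embedded exact Lagrangian submanifold of $\mathbb R^6$, and there are none by Gromov's theorem [G]. ∎

**(5.2) Corollary.** *If two ends of $g\in\mathcal M_\Lambda$ have the same data $(v_i,v_i')$, then $g$ is invariant under the reflection which exchanges them.*

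*Proof.* Apply part (b) of the Theorem to $g$ and its reflection. ∎

Since the conformal group is transitive on triples, the unmarked moduli space of three-ended metrics on $S^3$, introduced in [MPU2], is a manifold of dimension $12$ with no singular strata. Moreover every one of these metrics, whatever its necksizes, may be used as a summand in the connected sum theorem of that paper.

We have not determined the diffeomorphism type of $\mathcal M_\Lambda$; the analogy with [GKS] suggests that it is an open ball. With more than three ends, the Pohožaev identity no longer forces fast decay, and the core may contain long tubes on which the Jacobi operator has large index. Extending the Theorem to that case would require a replacement for Proposition (4.1).
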